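# Dynamic model checking for CMSO/tw+dp: subpolynomial worst-case updates on minor-closed graph classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The logic CMSO/tw+dp of Sau, Stamoulis, and Thilikos quantifies over sets of bounded annotated treewidth and has predicates for disjoint paths. Its sentences can be evaluated in quadratic time on every non-trivial minor-closed graph class. We prove a fully dynamic Algorithmic Meta-Theorem for the same logic and the same classes: *the truth value of a sentence can be maintained under edge insertions, edge deletions, and recolorings, deterministically, in worst-case time* $2^{O(\sqrt{\log n\log\log n})}=n^{o(1)}$ *per update.* This extends the dynamic form of Courcelle's theorem from bounded treewidth to every excluded minor, and it lowers the static running time to $n^{1+o(1)}$. The main tool is a version of the irrelevant-vertex technique in which any set of reduction steps can be undone without invalidating the others.

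## 1 Introduction

An *Algorithmic Meta-Theorem* (AMT) pairs a logic with a graph class and gives one algorithm for all problems that the logic defines on that class. Courcelle's theorem does this for counting monadic second-order logic (CMSO) and bounded treewidth [CE12].

For classes excluding a minor, Sau, Stamoulis, and Thilikos introduced the logic CMSO/tw+dp. It contains first-order logic with disjoint-paths predicates [GST23a], expresses a wide range of graph modification problems, and coincides with CMSO on classes of bounded treewidth.

**Proposition 1** ([SST25]). *There is an algorithm that decides whether a $K_h$-minor-free graph $G$ satisfies a sentence $\varphi$ of CMSO/tw+dp in time $f(|\varphi|,h)\cdot|G|^2$, for a computable function $f$.*

This also covers vertex-colored graphs, since colors can be encoded by pendant vertices. The algorithm removes irrelevant parts of the graph one at a time, and its authors ask whether the resulting quadratic bound can be beaten.

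**Dynamic meta-theorems.** A stronger demand is to keep the answer up to date while the graph changes. For Courcelle's theorem, Korhonen, Majewski, Nadara, Pilipczuk, and Sokołowski [KMNPS23] achieved amortized update time $n^{o(1)}$, and Korhonen [Kor25] improved this to amortized $O(\log n)$.

For unbounded treewidth, the results we know of concern first-order logic with modular counting on graphs of bounded degree [BKS18], or individual problems. These include planarity [HR20], subgraph counting [DT13], and domination and independence [BNPZ26]. The irrelevant-vertex technique has fast implementations for minor containment [KPS24] and on surfaces [GKST25], but they are static. This leaves the following question.

> *Can everything that Proposition 1 decides be maintained in subpolynomial time per update?* $\qquad(1)$

### 1.1 Our contribution

We answer (1) affirmatively. Put $\mu(n)=2^{\sqrt{\log n\log\log n}}$.

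**Theorem 2.** *There are a computable function $f$, an absolute constant $c_0$, and a deterministic data structure with the following properties.*

- *It is initialized with a sentence $\varphi$ of CMSO/tw+dp, an integer $h$, and a colored $K_h$-minor-free graph $G$ on $n$ vertices, in time $f(|\varphi|,h)\cdot n\cdot\mu(n)^{c_0}$.*
- *It supports inserting an edge, deleting an edge, and recoloring a vertex, provided that $G$ stays $K_h$-minor-free.*
- *Each update takes worst-case time $f(|\varphi|,h)\cdot\mu(n)^{c_0}$ and reports whether $G\models\varphi$.*

No embedding or decomposition is supplied, and updates need not respect one. Formulas with free vertex variables can be queried within the same time by temporarily coloring the arguments. To our knowledge, a subpolynomial worst-case bound is new even for CMSO on graphs of bounded treewidth. The initialization alone answers the question of [SST25] on subquadratic time.

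For many properties the promise on $G$ can be dropped.

**Corollary 3.** *Let $\mathcal C$ be a class that is definable in CMSO/tw+dp, is closed under edge deletion, and excludes a minor. Membership in $\mathcal C$ of an arbitrary, initially edgeless, dynamic graph can be maintained deterministically in amortized time $\mu(n)^{O(1)}$ per update.*

This applies to every non-trivial minor-closed class. It also applies to classes that are not minor-closed, such as the graphs that become planar after at most $k$ edge deletions.

### 1.2 Our techniques

**Sparsifiers.** Call a vertex a *terminal* once an update has involved it. We replace the non-terminal part of the graph by a small graph that behaves the same way whatever happens among the terminals, and we recurse on the result. The difficulty is that new terminals keep arriving, and each may change only a polylogarithmic part of the replacement.

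**Reductions that can be undone.** A new terminal may land where irrelevant material has already been removed. Ordinarily each removal is justified in the graph left by the previous ones, so restoring one can invalidate all later ones. We avoid this by fixing vertex weights and letting every quantifier choose its *lightest* witness. In a large flat wall, these witnesses avoid a subwall that can be computed from the wall's compass in the original graph. The same witnesses work for all walls at once.

**Low congestion.** We then reach bounded treewidth using reductions grouped into *regions*. Each region has bounded boundary and bounded treewidth at the time it is processed, and each vertex lies in $O(\log n)$ regions. A terminal forces us to undo only the regions that contain it.

**Novelties and borrowed ideas.** The two steps above and the recourse analysis of Section 5 are the new ingredients. The following are borrowed.

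- Annotating the quantifiers and exchanging witnesses across an untouched annulus come from [GST23a, SST25].
- Lemma 13 is a relative of linkage combing [GST23b].
- The separator recursions follow Frederickson [Fre87] and Baste, Sau, and Thilikos [BST23].
- Chains of vertex sparsifiers, and the passage from batches to worst-case bounds, are established tools of dynamic algorithms [CGHPS20, NS17, JS21].

**Organization of the paper.** Section 2 states the sparsification theorem and derives Theorem 2 from it. Section 3 treats flat walls, and Section 4 proves that reductions can be undone independently. Sections 5 and 6 construct the sparsifiers. Section 7 lists open problems.

## 2 Main definitions and formal statement of the results

Graphs are finite and simple, and carry a fixed finite set of colors (unary predicates). We work on a word RAM. Factors hidden by $O(\cdot)$ depend computably on $\varphi$, $h$, and the other fixed parameters of a statement. An $O(1)$ in an exponent is absolute. "Polynomial time" on an $N$-vertex graph means $O(N^{O(1)})$.

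### 2.1 Basic definitions from logic

A minor of $G$ is *$X$-rooted* if it has a model in which every branch set meets $X$. The *annotated treewidth* $\mathrm{tw}(G,X)$ is the largest treewidth of an $X$-rooted minor. It is at most $|X|$, and it does not grow when we pass to a subgraph or to a subset.

The atoms of CMSO/tw+dp are equality, adjacency, membership in a color or a set variable, congruences $|X|\equiv j\pmod p$, and the *dp-statements* $\mathsf{dp}(x_1,y_1,\dots,x_s,y_s)$. The last asserts that there are pairwise vertex-disjoint paths joining $x_i$ to $y_i$, where one-vertex paths are allowed. Formulas use Boolean connectives, vertex quantifiers, and the quantifiers $\exists_kX$ and $\forall_kX$, which range over sets with $\mathrm{tw}(G,X)\le k$. Quantification over edge sets is eliminated in Section 2.4.

Fix $h\ge4$ and a sentence in prenex form $\varphi=Q_1\xi_1\cdots Q_q\xi_q\,\psi$, where each $\xi_i$ is a vertex or set variable. Add colors $R_1,\dots,R_q$, and let $\hat\varphi$ be the sentence in which $\xi_i$ ranges only over elements or subsets of $R_i$. If every $R_i$ equals $V(G)\neq\emptyset$, then $\varphi$ and $\hat\varphi$ agree on $G$.

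### 2.2 Fragments and sparsifiers

For $I\subseteq V(G)$, the *fragment* $G\langle I\rangle$ consists of the *interior* $I$ with its colors, the uncolored *boundary* $N_G(I)$, and all edges with an end in $I$. A graph $G'$ is a *host* of this fragment if $G'\langle I\rangle=G\langle I\rangle$.

**Definition 4.** A fragment $F'$ *replaces* a fragment $F$ if its boundary is contained in that of $F$ and the following holds for every host $G'$ of $F$. Let $G''$ arise from $G'$ by deleting the interior of $F$ and adding $F'$, with its interior kept disjoint from the rest. Then $G'$ and $G''$ agree on $\hat\varphi$, and $G''$ is $K_h$-minor-free if $G'$ is.

Replacement is transitive, and replacing a part of a fragment yields a replacement of the whole. Fragments with disjoint, non-adjacent interiors can be replaced simultaneously.

The *items* of a graph are its vertices, edges, and vertex–color pairs. The *size* of a graph is its number of items. The *distance* between two graphs is the number of items that belong to exactly one of them.

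**Definition 5.** A *$\zeta$-round sparsifier* of $G$ with *recourse* $\kappa$ is an algorithm that receives terminal sets $T_1\subseteq\dots\subseteq T_\zeta\subseteq V(G)$ one at a time. On receiving $T_j$, it outputs a graph $G_j$ obtained from $G$ by substituting a replacement for $G\langle V(G)\setminus T_j\rangle$. The distance between $G_{j-1}$ and $G_j$ must be at most $\kappa(|T_j\setminus T_{j-1}|+1)$, where $T_0$ and $G_0$ are empty.

**Theorem 6.** *Every $N$-vertex $K_h$-minor-free graph has a $\zeta$-round sparsifier with recourse $O((\zeta\log N)^{O(1)})$. It is given by a uniform deterministic algorithm whose time per round is polynomial in $N$ and $\zeta$.*

### 2.3 Divisions

We use the following recursion several times. Given $M\subseteq V(G)$ and numbers $\alpha\ge1$ and $r\ge(40\alpha)^3$, start with the pair $(G,M)$. While some pair $(J,S)$ has $|S|>r$, write $J$ as a union of edge-disjoint subgraphs $J_1,J_2$ such that

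- each $V(J_i)$ contains at least a third of $S$, and
- $Z=V(J_1)\cap V(J_2)$ has at most $\alpha|S|^{2/3}$ vertices.

Then replace $(J,S)$ by the two pairs $(J_i,(S\cap V(J_i))\cup Z)$. Such a split can be read off a tree decomposition of $J$ whose bags have size at most $\alpha|S|^{2/3}$.

In every pair, $S\supseteq M\cap V(J)$, and all edges of $G$ at vertices of $V(J)\setminus S$ belong to $J$. The final graphs are the *pieces* of an *$r$-division of $(G,M)$*. For a piece $P$, let $\partial P$ be the set of its vertices that lie in another piece.

**Lemma 7.** *If all the splits exist, then the recursion has logarithmic depth, there are at most $\max\{1,6|M|/r\}$ pieces, and $\sum_P|\partial P|\le40\alpha|M|/r^{1/3}$.*

*Proof.* Assume $|M|>r$, as otherwise there is nothing to prove. If $|S|=w$, then $|Z|\le w/40$. The new sizes satisfy $w/3\le w_i\le3w/4$ and $w\le w_1+w_2\le w+2|Z|$. Concavity gives $w_1^{2/3}+w_2^{2/3}\ge1.2\,w^{2/3}$.

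Put $g(w)=20\alpha w/r^{1/3}-10\alpha w^{2/3}$. Then $g(w)\ge0$ for $w\ge r/3$, and the inequalities above give $|Z|+g(w_1)+g(w_2)\le g(w)$. Hence all sets $Z$ together have size at most $g(|M|)$. A split increases each of $\sum|\partial P|$ and $\sum|S|$ by at most $2|Z|$. Finally, each final set $S$ has at least $r/3$ elements. ∎

For a $K_h$-minor-free graph and $M=V(G)$, the linear-time algorithm of Reed and Wood [RW09] finds balanced separators of order $O(|J|^{2/3})$. So an $r$-division, whose pieces then have at most $r$ vertices, can be computed in time $O(|G|\log|G|)$.

### 2.4 Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2, assuming Theorem 6.* Suppose first that $\varphi$ quantifies over edges or edge sets, the bound on an edge set referring to its set of ends. Subdivide every edge once, using a pool of $O(n)$ spare vertices, and color the original vertices. On original vertices this changes neither dp-statements nor annotated treewidth.

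An edge set whose ends have annotated treewidth at most $k$ becomes a vertex set of annotated treewidth at most $\max\{k,2\}$. Indeed, a minimal rooted minor of larger treewidth has minimum degree at least three, so each branch set contains an end of its root edge. We can therefore quantify first over the ends and then over the subdividing vertices.

Now give every vertex all the colors $R_i$ and maintain $\hat\varphi$. We may assume that $n$ is so large that all hidden factors are at most $\log n$; otherwise we recompute from scratch. Set $r=\lceil\mu(n)\rceil$ and $\zeta=\lceil\log_rn\rceil+1$. Let $\kappa=(\log n)^{O(1)}$ be the recourse in Theorem 6 for graphs on at most $r$ vertices.

**Few batches.** We first build a structure that starts with the empty graph and accepts at most $\zeta$ *batches*. A batch lists the items in which the next graph differs from the current one.

The structure keeps $K_h$-minor-free graphs $G^0=G,G^1,\dots$ that agree on $\hat\varphi$. The size of $G^i$ is at most $n_i$, where $n_0=O(n)$ and the other bounds are defined below. The chain ends when $n_i\le r$, and there we evaluate $\hat\varphi$ by Proposition 1. At any other level, put $z_i=n_i/r^{1/3}$ and process a batch of size $b$ as follows.

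- If $b>z_i$, compute an $r$-division of the new $G^i$. Start a new sparsifier on each piece $P$, with terminals $\partial P$.
- If $b\le z_i$, make every vertex mentioned in the batch a terminal, and run one round in each piece that gains terminals. Then apply the batch. Newly created vertices are terminals that belong to no piece.

In both cases, $G^{i+1}$ is $G^i$ with the non-terminal fragment of each piece replaced as its sparsifier prescribes. A non-terminal has kept its colors and neighbors since the last division. So $G^i$ is a host of these fragments, and $G^{i+1}$ has the required properties.

After a division, $G^{i+1}$ has size $O(\kappa z_i)$. A batch of the second kind changes it by $O(\kappa b)$ items, since each non-terminal lies in only one piece. We may thus take $n_{i+1}=O(\kappa\zeta z_i)\le n_i/r^{1/4}$.

In both cases the level spends time $b\,r^{O(1)}$ and passes on a batch of size $O(\kappa\zeta b)$. The number of levels is at most an absolute constant times $\log n/\log r$, and $(\log n)^{\log n/\log r}\le\mu(n)$. Hence a batch of size $b$ costs $(b+1)\mu(n)^{O(1)}$ in total.

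**Single updates.** Store the memory of this structure, and the input graph, in persistent search trees, reclaiming unreachable nodes lazily. At logarithmic overhead, old versions can then be extended independently.

For $0\le i<\zeta$ and every multiple $t$ of $r^i$, we build a version $\mathcal D_i(t)$ that represents the graph after $t$ updates. The work is spread over the updates $t,\dots,t+r^i-1$. All versions $\mathcal D_i(0)$ are built at initialization.

The version $\mathcal D_{\zeta-1}(t)$ is built from the empty structure by one batch of size $O(n)=O(r^{\zeta-1})$. For smaller $i$, we obtain $\mathcal D_i(t)$ from the latest completed version $\mathcal D_{i+1}(t')$ by one batch, where $t-t'\le2r^{i+1}$. No version receives more than $\zeta$ batches, and each value of $i$ costs $r\,\mu(n)^{O(1)}$ per update. The version $\mathcal D_0(t)$ is completed during update $t$ and gives the answer. ∎

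*Proof of Corollary 3.* We postpone insertions as in [EGIS96]. Assume that the edgeless graph is in $\mathcal C$, since otherwise the answer is always negative. Keep a spanning subgraph $G_0\in\mathcal C$ of $G$ and a list of the other edges. Inserted edges join the list, and deleted edges are removed from wherever they are.

After each update, move edges from the list to $G_0$ until the list is empty or an edge takes $G_0$ out of $\mathcal C$. In the latter case, move that edge back. Then $G\in\mathcal C$ if and only if the list is empty. If $\mathcal C$ excludes $K_h$, all graphs tested exclude $K_{h+1}$, so Theorem 2 applies. Each update causes $O(1)$ tests, amortized. ∎

## 3 Flat walls in tame graphs

### 3.1 Tame graphs

A graph is *$\lambda$-tame* if each of its connected minors $J$ satisfies $\mathrm{tw}(J)\le\lambda\cdot\mathrm{diam}(J)$. Such a graph excludes $K_{\lambda+2}$ as a minor. It also excludes the $(2\lambda+1)\times(2\lambda+1)$ grid with an added universal vertex.

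**Observation 8.** *The $\lambda$-tame graphs are closed under minors and clique-sums, and include all graphs on at most $\lambda$ vertices.*

*Proof.* Only clique-sums need an argument. Let $G_1\cap G_2$ be a clique. It suffices to consider connected minors $J$ of $G_1\cup G_2$ obtained without deleting edges. The branch sets that meet $G_i$ induce a subgraph $J_i$ of $J$, which is a minor of $G_i$. We have $J=J_1\cup J_2$, and $J_1\cap J_2$ is a clique. So $\mathrm{diam}(J_i)\le\mathrm{diam}(J)$ and $\mathrm{tw}(J)=\max_i\mathrm{tw}(J_i)$. ∎

We use the Graph Minors structure theorem in Grohe's form [Gro03]. See [GKR13] for the algorithm and [KTW20] for explicit bounds.

**Proposition 9.** *For every $h$ there are $a$ and $\lambda$ such that every $N$-vertex $K_h$-minor-free graph has a tree decomposition with at most $N$ nodes and adhesion at most $a$, in which each torso becomes $\lambda$-tame after deleting at most $a$ vertices. The decomposition and these vertices can be found in polynomial time.*

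### 3.2 Walls and compasses

For odd $m\ge3$, take the grid on $[2m]\times[m]$ and delete the edges between $(x,y)$ and $(x,y+1)$ with $x+y$ even. Then delete the two vertices of degree one. An *$m$-wall*, or wall of *height* $m$, is a subdivision of this graph.

The vertices $(2x-1,y)$ and $(2x,y)$ *lie over* the point $(x,y)\in[m]^2$. The *perimeter* is the outer cycle, the *corners* are the ends of the first and last rows, and the *central vertices* lie over the central point. A square $\Sigma\subseteq[m]^2$ of odd side at least three that avoids the border of $[m]^2$ defines a *subwall*: take the vertices over $\Sigma$ with the subdivided edges between them, and prune the two pendant paths.

For a wall $W$ in a graph $G$, let $\mathrm{int}(W)$ be the vertex set of the component of $G$ minus the perimeter that contains the rest of $W$. The *compass* $K(W)$ consists of $\mathrm{int}(W)$ and the vertices of the perimeter. The wall is *flat* if $G[K(W)]$ has no two disjoint paths joining the two pairs of opposite corners.

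**Proposition 10.** *The following hold, with computable constants.*

- (a) [DH08] *A $K_t$-minor-free graph of treewidth at least $c_tm$ contains an $m$-wall.*
- (b) [KTW18] *Given a wall of height at least $c_tm$ in a $K_t$-minor-free graph $G$, one can find in polynomial time a set $A'$ of at most $c_t$ vertices and an $m$-wall, contained in the given wall, that is flat in $G-A'$.*
- (c) (A standard consequence of the two paths theorem; see [RS95].) *A subwall $W'$ of a flat wall $W$ is flat, and $K(W')\cap V(W)=V(W')$.*
- (d) [RS95, RS12] *For every $s$, deleting a central vertex of a sufficiently high flat wall changes no dp-statement that has at most $s$ paths and no end in the compass.*
- (e) [DFHT04] *If a set $X$ contains at least $g^4$ points of a square grid at distance at least $g$ from its border, then the $g\times g$ grid is an $X$-rooted minor.*

Let $W$ be a flat $m$-wall. Define a projection $\pi:K(W)\to[m]^2$ as follows. A vertex over a point maps to that point. All vertices subdividing an edge follow one of its ends. Each component of $G[K(W)]-V(W)$ follows one of its neighbors in $W$.

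The fibers of $\pi$ form a model of the $m\times m$ grid. By (c), the subwall $W'$ on a square $\Sigma$ satisfies
$$\pi(K(W'))\subseteq\Sigma,\qquad\pi^{-1}(\Sigma\setminus\mathrm{border}(\Sigma))\subseteq\mathrm{int}(W').\tag{2}$$
Applying (e) to this model gives the following form of the locality observed in [SST25].

**Observation 11.** *Let $k\ge1$. If $\mathrm{tw}(G[K(W)],X\cap K(W))\le k$, then $\pi(X\cap K(W))$ has fewer than $(k+1)^4$ points at distance at least $k+1$ from the border.*

For the rest of this section, $B$ is a $\lambda$-tame graph.

**Lemma 12.** *For every odd $m\ge3$ there is $\alpha\ge1$ with the following property. Let $J$ be a subgraph of $B$. Let $\mathcal Z$ be a family of $b$ vertex sets, each of which is a singleton or is connected in $B$ and disjoint from $J$. If $\mathrm{tw}(J)>\alpha\sqrt{b+1}$, then $J$ contains an $m$-wall that is flat in $B$ and whose compass in $B$ meets no member of $\mathcal Z$. For bounded $b$, it can be found in polynomial time.*

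*Proof.* By (a) and (b), $J$ contains a wall $W$ of height $\Omega(\alpha\sqrt{b+1})$ that is flat in $B-A'$, where $|A'|=O(1)$. Put $g=2\lambda+1$. By (e) and tameness, the neighbors of a vertex of $A'$ project to fewer than $g^4$ points at distance at least $g$ from the border.

For large $\alpha$, this central area contains $|A'|g^4+b+1$ disjoint squares of side $m$. By (2), the compasses of their subwalls are disjoint, and at least $b+1$ of them have no neighbor in $A'$. These subwalls have the same compasses in $B$, so they are flat in $B$. A connected set that is disjoint from $J$ and meets one of these compasses is contained in it. So each member of $\mathcal Z$ rules out at most one subwall.

For bounded $b$, the initial wall has bounded height and is found in polynomial time [RS95]. ∎

### 3.3 Annuli behave like small separators

**Lemma 13.** *For every $s$ there is $\ell$ with the following property. Let $W^-$ and $W^+$ be concentric subwalls of a flat wall of $B$, with $W^+$ higher by $2\ell$. Call $O=\mathrm{int}(W^+)\setminus K(W^-)$ their annulus. In polynomial time one can find $Z\subseteq E(B[O])$, a set $U\subseteq O$ with $|U|\le\ell$, and a set $V'$ with $K(W^-)\subseteq V'\subseteq\mathrm{int}(W^+)\setminus U$ such that:*

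- (i) *$N_{B-Z}(V')\subseteq U$;*
- (ii) *in any graph in which the vertices of $O$ have the same neighbors as in $B$, deleting $Z$ changes no dp-statement that has at most $s$ paths and no end in $O$.*

*Proof.* Take $\alpha$ from Lemma 12 for a height sufficient for Proposition 10(d). Put $t=\lceil\alpha\sqrt3\rceil$ and $\ell=t+3$. The graph $J=B[O]$ contains the perimeters $C_1,\dots,C_{t+2}$ of the concentric subwalls strictly between $W^-$ and $W^+$.

While $\mathrm{tw}(J)>t$, apply Lemma 12 with $\mathcal Z$ consisting of $K(W^-)$ and the perimeter of $W^+$. The resulting wall has its compass in $O$. A central vertex has degree three in this wall, so one of its wall edges lies on no $C_i$. Delete that edge from $J$ and add it to $Z$. Each wall is present and flat when its edge is deleted, so Proposition 10(d) gives (ii).

At the end, every path of $J$ from $C_1$ to $C_{t+2}$ meets all the cycles. If there were $t+2$ disjoint such paths, the unions of a path and a cycle would form a bramble of order $t+2$, contradicting $\mathrm{tw}(J)\le t$. By Menger's theorem, a set $U$ of at most $t+1$ vertices meets all these paths.

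Every path of $B-Z$ from $K(W^-)$ to the perimeter of $W^+$ contains such a path. So we may take for $V'$ the component of $B-Z-U$ that contains $K(W^-)$. ∎

## 4 Simultaneous irrelevance

In Sections 4 and 5, $G$ is a colored $N$-vertex graph, $A$ is a set of at most $a$ of its vertices, and $B=G-A$ is $\lambda$-tame. Flatness and compasses always refer to $B$.

Give the vertices of $B$ distinct powers of two as weights. All other vertices, including those of a host, have weight zero. In a host, we regard the vertices of $A$ that are present as a color, also called $A$.

### 4.1 Dealing with apices

Write $\mathsf{dp}^\circ$ for the disjoint-paths predicate evaluated after deleting $A$. It is false if one of its arguments lies in $A$.

**Lemma 14.** *On graphs with $|A|\le a$, every dp-statement and every statement $\mathrm{tw}(\cdot,X)>k$ is equivalent to a computable formula $\exists y_1\cdots\exists y_p\,\chi$. Here $\chi$ is a Boolean combination of equalities, adjacencies, memberships in $A$ or $X$, and $\mathsf{dp}^\circ$-atoms.*

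*Proof.* We have $\mathrm{tw}(\cdot,X)>k$ if and only if some minor-minimal graph of treewidth greater than $k$ is an $X$-rooted minor. These graphs have computably bounded size [Lag98]. A minimal model of one is a subdivision of a graph of bounded size with specified branch vertices in $X$. A dp-statement is likewise witnessed by a subdivision with specified branch vertices.

Name the branch vertices, the vertices of $A$ on the subdivision, and their neighbors along it. Deleting the branch vertices and $A$ leaves boundedly many disjoint paths with named ends. One $\mathsf{dp}^\circ$-atom asserts the existence of these paths, with the branch vertices outside $A$ included as one-vertex paths. Take the disjunction over the finitely many ways in which the named vertices can fit together. ∎

Fix $k\ge1$ that is at least every bound in $\varphi$, and at least every $p$ that Lemma 14 gives for the atoms and bounds of $\varphi$. Call a formula *guarded* if it uses $\mathsf{dp}^\circ$ in place of $\mathsf{dp}$ and all its set quantifiers have the form $\exists X\,\theta$, where $\theta$ implies $\mathrm{tw}(\cdot,X)\le k$. By Lemma 14, every CMSO/tw+dp formula with bounds at most $k$ is equivalent to a guarded formula.

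### 4.2 Lightest witnesses avoid a subwall

**Lemma 15.** *Let $\Theta$ be a finite set of guarded formulas $\theta(\bar X,X)$ whose free variables are set variables, each implying $\mathrm{tw}(\cdot,X)\le k$. For every odd $m'\ge3$ there is $m$ such that, given a flat $m$-wall $W$ of $B$, one can find in polynomial time an $m'$-subwall $W'$ with the following property.*

*Let $G'$ be any host of $G\langle K(W)\rangle$, let $\theta\in\Theta$, and let the sets $\bar X$ be disjoint from $K(W)$. Then every set $X$ of minimum weight with $G'\models\theta(\bar X,X)$ is disjoint from $K(W')$.*

*Proof.* Let $s$ bound the number of paths in the atoms of $\Theta$, take $\ell$ from Lemma 13, and put $\beta=(k+1)^4$. Let $\rho_0$ bound the quantifier ranks in $\Theta$, and put $\nu=2\beta^{\rho_0+1}$.

**Step 1: a local graph.** Let $W^\circ$ be a central subwall, whose height is fixed in Step 3. Around it take a long sequence of annuli as in Lemma 13, with the outer wall of each strictly inside the inner wall of the next. Choose $m$ so that all of them lie at distance at least $k+1$ from the border.

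For the $j$-th annulus, let $D_j\subseteq E_j$ be the compasses of its two walls, and let $Z_j,U_j,V_j$ be given by Lemma 13. Enumerate each $U_j$. Let $L_j$ be the graph on $V_j\cup U_j$ formed by the edges of $B-Z_j$ that have an end in $V_j$. For $i<j$ put $M_{ij}=(L_j-Z_i)-V_i$. Then $L_j-Z_i=L_i\cup M_{ij}$, and these two subgraphs share exactly the vertices of $U_i$.

Color the pair $i<j$ by $|U_i|$, $|U_j|$, and the dp-statements that hold in $M_{ij}$ on the enumerated vertices of $U_i\cup U_j$. There are boundedly many colors. By Ramsey's theorem, we may keep $\nu+1$ annuli whose pairs all have the same color. Number them $1,\dots,\nu+1$.

Let $L=L_{\nu+1}$. Equip it with the colors of $G$ and with new colors for the sets $N_G(v)$ with $v\in A$, the sets $D_j$, and the individual vertices of $U_{\nu+1}$.

Two assignments in $L$ are *$\rho$-equivalent* if they satisfy the same CMSO/tw+dp formulas of quantifier rank at most $\rho$, with bounds at most $k$ and moduli from $\Theta$. For a fixed list of variables there are boundedly many classes, each defined by a computable formula of rank $\rho$. This gives the usual extension property. If two assignments are $(\rho+1)$-equivalent, then any extension of one by a vertex, or by a set $Y$ with $\mathrm{tw}(L,Y)\le k$, is $\rho$-equivalent to some extension of the other.

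**Step 2: an exchange property.** For $1\le i\le j\le\nu$, the *zone* $[i,j]$ is the set $E_j\setminus D_i$. Its *length* is $j-i+1$, its *inside* is $D_i$, and its *outside* is $V(G')\setminus E_j$. Two assignments in $G'$ are *$u$-similar* if there is a zone of length at least $2\beta^u$ such that:

- no assigned vertex or set meets the zone;
- the assignments agree on the outside, meaning that they use the same outside vertices for the same variables and their sets have the same traces there;
- their restrictions to the inside are $(\ell+u)$-equivalent in $L$.

*Claim. Assignments that are $u$-similar satisfy the same subformulas of $\Theta$ of quantifier rank at most $u$.*

We use induction on the subformula. Boolean connectives are immediate.

Consider an existential quantifier and a witness for the first assignment. The witness is a vertex or a set of annotated treewidth at most $k$. The zone contains $\beta$ zones of length $2\beta^{u-1}$ with disjoint index ranges, and by (2) their projections are disjoint. By Observation 11, the witness avoids one of them, say $[i',j']$.

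The part of the witness in $D_{i'}$ has annotated treewidth at most $k$ in $L$, because $L$ is a subgraph of $G'$. The extension property provides a matching part for the second assignment, and this lies in $D_{i'}$ because $D_{i'}$ is a color. Keep the outside part unchanged. The extended assignments are $(u-1)$-similar, so induction applies. The converse direction is symmetric.

It remains to treat the atoms. Equalities, memberships, and congruences are preserved. So is adjacency, since an outside vertex adjacent to the inside belongs to $A$.

For $\mathsf{dp}^\circ$ we use the following gluing fact. Let a graph be the union of two edge-disjoint subgraphs that share a vertex set $U$. Then a dp-statement depends on either subgraph only through its dp-statements on $U$ and on the path ends it contains. Indeed, a system of disjoint paths meets the subgraph in disjoint paths, possibly with one vertex, and these can be exchanged for any others with the same ends.

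Let $i<j$ be the first two indices of the zone. Put $H=G'-A$ and $H_j=(H-Z_j)-V_j$. We may assume that no argument of the atom is in $A$, so each lies in $D_i$ or outside $E_j$. Write $\oplus$ for disjoint union followed by identifying $U_{\nu+1}$ with $U_j$ along their enumerations. The dp-statement has the same truth value in the four graphs
$$H,\qquad L_i\cup M_{ij}\cup H_j,\qquad(L_i\cup M_{i,\nu+1})\oplus H_j,\qquad L\oplus H_j.$$
The first step deletes $Z_j$ and then $Z_i$, using Lemma 13(ii). The second uses the Ramsey coloring and the gluing fact. The third restores $Z_i$, again by Lemma 13(ii).

In the last graph, the truth value depends on the inside arguments only through the dp-statements of $L$ on them and on $U_{\nu+1}$. These are determined by the $\ell$-equivalence class. This proves the claim.

**Step 3: choosing $W'$.** Partition the sets $Y$ with $\mathrm{tw}(L,Y)\le k$ by $(\ell+\rho_0)$-equivalence, and take the lightest set of each class as its *representative*. The number of classes is at most some $p_0$ that does not depend on the height of $W^\circ$.

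The graph $B[K(W^\circ)]$ is a subgraph of $L$, so Observation 11 applies to $W^\circ$ and each representative. Choose $W^\circ$ high enough to contain $p_0\beta+1$ disjoint squares of side $m'$ at distance at least $k+1$ from its border. The compass of one of their subwalls avoids every representative. This subwall is $W'$.

Each representative can be computed by at most $N+1$ calls of Proposition 1 on $L$. Scan the vertices from heaviest to lightest, and forbid a vertex whenever the class still has a member that avoids all forbidden vertices.

Now let $X$ have minimum weight subject to $G'\models\theta(\bar X,X)$. By Observation 11, it avoids a zone $[i,j]$ of length $2\beta^{\rho_0}$. Let $Y=X\cap D_i$, and let $Y'$ be the representative of its class. Then $Y'\subseteq D_i$, and the assignments $(\bar X,X)$ and $(\bar X,(X\setminus Y)\cup Y')$ are $\rho_0$-similar. The claim and the minimality of $X$ give $Y=Y'$. Since $K(W')\subseteq D_i$, the set $X$ avoids $K(W')$. ∎

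### 4.3 Editing many walls

Identify vertices with singletons, so that each $\xi_i$ takes a set $X_i$ as its value. Let $\varphi_i(X_1,\dots,X_i)$ be the part of $\hat\varphi$ that follows its $i$-th quantifier. Let $\theta_i$ say that $X_i$ lies in the range of that quantifier and that $\varphi_i$ is true, if $Q_i$ is existential, or false, if $Q_i$ is universal.

Given a sufficiently high flat wall $W=W^0$, apply Lemma 15 repeatedly to obtain $W^0\supseteq W^1\supseteq\dots\supseteq W^{q+1}$.

- For $i\le q$, obtain $W^i$ from $W^{i-1}$ using $\{\theta_i\}$.
- For the last step, use the formulas "$|X|\le p$ and some $\bar y$ in $X$ satisfies $\chi$". Here $\exists\bar y\,\chi$ ranges over the formulas of Lemma 14 for the dp-atoms and bounds of $\varphi$.

Fix the height $m$ of $W$ so that $W^{q+1}$ is high enough for Proposition 10(d) to apply to all atoms of these formulas $\chi$. Let $e(W)$ be an edge of $W^{q+1}$ at one of its central vertices.

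The *edit* of $W$ deletes $e(W)$ and removes $K(W^i)$ from the color $R_i$, for each $i\le q$. Edits are always computed in the unedited graph $G$. A sequence of flat $m$-walls of $B$ is *admissible* if no wall contains the edge $e(W)$ of an earlier wall $W$. The walls may overlap arbitrarily. Note that **every subsequence of an admissible sequence is admissible**.

**Lemma 16.** *Let $G'$ be a host of $G\langle K(W)\rangle$ for every wall $W$ of an admissible sequence. Let $G''$ be the result of performing all their edits in $G'$. Then $G'$ and $G''$ agree on $\hat\varphi$.*

*Proof.* We first show that the dp-atoms and treewidth bounds of $\varphi$ have the same value in both graphs whenever their arguments avoid every $K(W^q)$.

Consider such a statement, written as $\exists\bar y\,\chi$. It asserts the existence of paths or of a rooted minor, so it holds in $G'$ if it holds in $G''$. Conversely, suppose that it holds in $G'$. Take a lightest set of at most $p$ vertices that contains a witness $\bar y$. By Lemma 15, this one set avoids $K(W^{q+1})$ for every $W$.

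Now delete the edges $e(W)$ in the order of the sequence. By admissibility, each $W^{q+1}$ is still present when its turn comes, and it is still flat once $A$ is removed. By Proposition 10(d), the $\mathsf{dp}^\circ$-atoms of $\chi$ keep their values. The other atoms are unaffected, so the statement holds in $G''$.

Call $(X_1,\dots,X_i)$ *clear* if each $X_j$ avoids every $K(W^j)$. We prove by downward induction on $i$ that $\varphi_i$ has the same value in $G'$ and $G''$ on clear tuples. The case $i=q$ follows from the above, because $\psi$ does not mention the colors $R_j$.

Let $(X_1,\dots,X_{i-1})$ be clear. If $X_i$ satisfies $\theta_i$ in $G''$, then it lies in the reduced color $R_i$. So the extended tuple is clear, and $X_i$ satisfies $\theta_i$ in $G'$.

If some set satisfies $\theta_i$ in $G'$, take a lightest one. The earlier sets avoid every $K(W^{i-1})$, so by Lemma 15 this set avoids every $K(W^i)$. It therefore satisfies $\theta_i$ in $G''$. This completes the induction, and the case $i=0$ is the lemma. ∎

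## 5 Sparsifiers for tame graphs with apices

### 5.1 A hierarchy of regions

**Lemma 17.** *In polynomial time one can compute:*

- *spanning subgraphs $B=B_0\supseteq\dots\supseteq B_\Lambda$, with $\Lambda\le\log N$, whose components have the same vertex sets;*
- *sets $X_0,\dots,X_\Lambda\subseteq V(B)$ with $X_\Lambda=\emptyset$;*
- *an admissible sequence of walls.*

*Call the components of $B_i-X_i$ the regions of level $i$. Then, for some constants $r_1$ and $\tau$:*

- (i) *for a region $C$ of level $i$, the set $\partial C=N_{B_i}(C)$ has at most $r_1$ vertices, and $B_i\langle C\rangle$ has treewidth at most $\tau$;*
- (ii) *each wall is assigned to a region of level less than $\Lambda$ that contains its compass, and $E(B_i)\setminus E(B_{i+1})$ consists of the edges $e(W)$ of the walls assigned to level $i$.*

*Proof.* Take $\alpha$ from Lemma 12 for the height $m$ of Section 4.3. Put $r_0=(120\alpha)^3$ and $\eta=\lceil\alpha\sqrt{r_0+1}\rceil$. We also construct sets $M_i$ with
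$$|M_i|\le N/2^i,\qquad\mathrm{tw}(B_i-M_i)\le\eta,$$
starting with $M_0=V(B)$.

**A coarse division.** Let $J\subseteq B_i$ and $S\supseteq M_i\cap V(J)$. Then $J$ has no grid minor of side $(\eta+1)(\lfloor\sqrt{|S|}\rfloor+1)$, since some subgrid of side $\eta+1$ would avoid $S$. By Proposition 10(a), $\mathrm{tw}(J)=O(\sqrt{|S|+1})$. Treewidth can be approximated in polynomial time within a factor logarithmic in its value [Ami10]. So the splits of Section 2.3 can be computed for some constant $\alpha'$ that depends only on $\eta$ and $\lambda$.

Put $r_1=(160\alpha')^3$ and $\tau=\eta+r_1$. If $|M_i|\le r_1$, stop with $\Lambda=i$. Otherwise compute an $r_1$-division of $(B_i,M_i)$ and let $X_i=\bigcup_P\partial P$. Every piece has treewidth at most $\tau$, which gives (i). By Lemma 7, $\sum_P|\partial P|\le|M_i|/4$.

**A fine division.** For each piece $P$, try to compute an $r_0$-division of $(P,\partial P)$ with constant $3\alpha$. For every pair $(J,S)$ that arises, including the final ones, test whether
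$$\mathrm{tw}(J)\le\alpha\sqrt{|S|+1}.\tag{3}$$
If (3) holds, any required split exists. If it fails, Lemma 12 gives an $m$-wall $W\subseteq J$ that is flat in $B$ and satisfies $K(W)\cap S=\emptyset$. Append $W$ to the sequence, delete $e(W)$, and restart on $P$. These steps take polynomial time because $|S|\le r_1$.

The sequence is admissible, since each wall lies in the current graph. Each deleted edge lies on a cycle, so the components keep their vertex sets.

We check (ii). Every vertex of $K(W)$ has a path to $W$ in the current graph, and this path stays in $K(W)$ until it first meets $W$. So $K(W)$ is connected in the current graph. As it avoids $S$, it lies in $V(J)\setminus S$, and hence in a single region of level $i$.

Eventually all tests succeed. Let $B_{i+1}$ be the remaining graph, and let $M_{i+1}$ consist of $X_i$ and the boundaries of all fine pieces. By Lemma 7, the fine boundaries inside $P$ have total size at most $|\partial P|$. Thus $|M_{i+1}|\le|M_i|/2$. By (3), every fine piece has treewidth at most $\eta$, and therefore so does $B_{i+1}-M_{i+1}$. ∎

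### 5.2 Adding terminals

Both $\hat\varphi$ and $K_h$-minor-freeness are CMSO-definable. The *type* of a fragment with an enumerated boundary is its CMSO-type, for a quantifier rank and moduli sufficient for both properties. We use three standard facts [CE12].

- Fragments of the same type replace each other.
- There are finitely many types for each boundary size.
- For bounded treewidth and boundary size, the type of a fragment is computable in linear time, and the set of all types that occur is computable.

**Lemma 18.** *A fragment of bounded treewidth with $b$ boundary vertices has a replacement of size $O(b+1)$, computable in polynomial time.*

*Proof.* Apply Lemma 7 with $M$ equal to the boundary and with constant $r$. For each of the $O(b+1)$ final pairs $(P,S)$, replace the fragment with interior $V(P)\setminus S$ by a smallest one of the same type. ∎

**Lemma 19.** *The conclusion of Theorem 6 holds for $G$, given $A$.*

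*Proof.* Apply Lemma 17. For each region $C$ of level $i$, compute an elimination tree of $B_i[C]$ of depth $O(\log N)$. This is a rooted tree on $C$ such that the ends of every edge of $B_i[C]$ are in ancestor relation.

Let $\mathrm{up}(v)$ be the union, over all regions $C$ containing $v$, of $\partial C$ and the ancestors of $v$ in the tree of $C$, including $v$ itself. Put $\mathrm{down}(u)=\{v:u\in\mathrm{up}(v)\}$. We have $|\mathrm{up}(v)|\le\Delta$ for some $\Delta=O(\log^2N)$. Set
$$g=1+r_1(\Lambda+1),\qquad d_0=2g\Delta,\qquad d=\zeta d_0.$$

**The state.** For the current terminal set $T$, we keep a growing set $\hat T$ with $T\setminus A\subseteq\hat T\subseteq V(B)$. A region is *hit* if it meets $\hat T$. Define
$$Y=\hat T\cup\bigcup_{C\text{ hit}}\partial C.$$
In round $j$, add the new terminals outside $A$ to $\hat T$. Then, as long as some $u\notin\hat T$ has $|\mathrm{down}(u)\cap Y|>jd_0$, add $u$ as well.

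Suppose that there are $b$ new terminals and $b'$ further additions. Each addition puts at most $g$ vertices into $Y$. For each further addition $u$, the set $\mathrm{down}(u)\cap Y$ gained more than $d_0$ vertices in this round. Hence $b'd_0\le\Delta g(b+b')$, which gives $b'\le b$. So the round adds at most $2gb$ vertices to $Y$ and hits at most $2b(\Lambda+1)$ new regions.

Let $G^*$ be $G$ after the edits of all walls assigned to regions that are not hit. Their compasses avoid $T$. By Lemma 16, and because edits add no edges, $G^*\langle V(G)\setminus T\rangle$ replaces $G\langle V(G)\setminus T\rangle$.

Let $B^*$ be the union of $B_\Lambda$ and the graphs $B_i\langle C\rangle$, over all levels $i$ and all hit regions $C$ of level $i$. This graph only grows. By Lemma 17(ii), it contains $G^*-A$. Below, *component* means a component of $B^*-Y$, and neighborhoods are taken in $B^*$.

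**The components.** If a component $Q$ meets no hit region, then its region of level $\Lambda$ is a component of $B$ that avoids $\hat T$. So $Q$ is a component of $B_\Lambda$ and has no neighbors.

Otherwise, let $C$ be a hit region of the lowest level $i$ that meets $Q$. Since the boundaries of hit regions lie in $Y$, every edge of $B^*$ at $Q$ comes from $B_\Lambda$ or from a hit region that meets $Q$. All these edges belong to $B_i$. As $Q$ avoids $\partial C$, we get $Q\subseteq C$. In both cases, $B^*\langle Q\rangle$ has treewidth at most $\tau$.

In the second case, some $u\in Q$ is an ancestor of all of $Q$ in the tree of $C$. Then
$$\text{every neighbor of }Q\text{ lies in }\partial C\text{, or is an ancestor or a descendant of }u.\tag{4}$$
Since $u\notin\hat T$, it follows that $|N(Q)|\le\Delta+d\le2d$.

**The output.** Merge components that have the same neighborhood into one *part* if that neighborhood has at most $\lambda+1$ vertices. Every other component is a part by itself.

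Parts are disjoint, non-adjacent, and free of terminals. Their fragments in $G^*$ have bounded treewidth and $O(d)$ boundary vertices. We output $G^*$ with each of these fragments replaced as in Lemma 18, using new names for interior vertices. An unchanged fragment keeps its previous replacement. This output is valid and is computed in polynomial time. For $\hat T=\emptyset$ it has size $O(1)$.

We need one counting fact:
$$\text{for }\Phi\subseteq Y,\text{ only }O(|\Phi|+1)\text{ parts have their neighborhood in }\Phi.\tag{5}$$
To see this, go through the components with neighborhood in $\Phi$. Whenever one has two neighbors that are not yet adjacent, contract it to an edge between them. This builds a $K_{\lambda+2}$-minor-free graph on $\Phi$, so it happens $O(|\Phi|)$ times. The neighborhood of every remaining component is a clique of that graph. Such cliques have at most $\lambda+1$ vertices, and by bounded degeneracy there are $O(|\Phi|+1)$ of them.

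Next, a vertex $y\in Y$ is adjacent to only
$$O(\Delta\cdot|\mathrm{down}(y)\cap Y|)\tag{6}$$
parts. Let $Q$ be a component adjacent to $y$, with $C$ and $u$ as in (4). At most $\Delta$ components have $u\in\mathrm{up}(y)$. For the others, we show that $N(Q)$ is contained in $\bigcup_{v\in\mathrm{down}(y)\cap Y}\mathrm{up}(v)$.

- If $y$ is an ancestor of $u$, then by (4) each neighbor of $Q$ lies in $\mathrm{up}(y)\cup\mathrm{down}(y)$.
- If $y\in\partial C$, then $C\subseteq\mathrm{down}(y)$, and $\partial C\subseteq\mathrm{up}(v)$ for any $v\in C\cap\hat T$.

Thus (6) follows from (5).

**The recourse.** Consider a round with $b$ new terminals. Call a vertex of the new $Y$ *touched* if it has just entered $Y$ or lies in a newly hit region. The root of such a region was not in $\hat T$, so the region contained at most $d$ old vertices of $Y$. Hence there are $O(bd^2)$ touched vertices. None of them belonged to the old $\hat T$, so
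$$\sum_{y\text{ touched}}|\mathrm{down}(y)\cap Y|\le d\cdot O(bd^2)+\Delta\cdot2gb=O(bd^3).\tag{7}$$

Every changed item of $G^*[Y\cup A]$ involves a touched vertex. For each edge of $B^*$, one end lies in $\mathrm{up}$ of the other. So a touched vertex $y$ has at most $a+\Delta+|\mathrm{down}(y)\cap Y|$ neighbors in $G^*[Y\cup A]$. By (7), only $O(bd^3)$ of these items change.

Let $Q$ be a new component with no touched neighbor. It meets no newly hit region $C$, since a path in $C$ from $Q$ to $\hat T$ would leave $Q$ at a touched vertex. Hence no new edge of $B^*$ is incident with $Q$, and no edit affecting $Q$ was undone. All neighbors of $Q$ were already in $Y$. So $Q$ is *preserved*: it was a component before, with the same neighborhood and the same fragment.

An old component that is not preserved either contains a new vertex of $Y$ or lies in a new component with a touched neighbor. In the latter case, its old neighborhood is contained in the neighborhood of that new component.

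Call a set *critical* if it is the neighborhood of a new part with a touched neighbor, or of an old component that contains a new vertex of $Y$. By (6) and (7), there are $O(bd^4)$ critical sets. We have shown that a part, old or new, can change only if its neighborhood lies in a critical set. By (5), each critical set accounts for $O(d)$ old and new parts, each with a replacement of size $O(d)$.

The outputs therefore differ in $O(bd^6)$ items, and $d=O(\zeta\log^3N)$. ∎

## 6 Sparsifiers for minor-free graphs

Take $a$ and $\lambda$ from Proposition 9. For a node $t$ of a rooted decomposition as in that proposition, let $\beta(t)$ be its bag and $A_t$ its set of deleted vertices. Let $\sigma(t)$ be the intersection of $\beta(t)$ with the parent's bag, which is empty at the root.

Let $\mathrm{top}(v)$ be the highest node whose bag contains $v$. Let $V_t$ be the set of vertices $v$ with $\mathrm{top}(v)$ in the subtree of $t$. Then $N(V_t)\subseteq\sigma(t)$.

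### 6.1 Fragments with a small boundary

**Lemma 20.** *There is a computable constant $c$ such that every fragment of a $K_h$-minor-free graph with at most $2a$ boundary vertices has a replacement with at most $c$ vertices, computable in polynomial time.*

*Proof.* For an integer $c$, let $\tau(c)$ be the constant of Lemma 17 for tameness $\max\{\lambda,c\}$ and $4a$ apices. Call $c$ *good* if every fragment with at most $3a$ boundary vertices and treewidth at most $\tau(c)+4a$ has the type of a fragment with at most $c$ vertices.

Every sufficiently large $c$ is good, because there are only finitely many types altogether. Goodness is decidable by the facts preceding Lemma 18. So we can compute a good $c$.

Let $S$ be the boundary of the given fragment, and decompose its interior by Proposition 9. Working bottom-up, we find for each $t$ a replacement with at most $c$ vertices for the fragment with interior $V_t$. The boundary of this fragment lies in $\sigma(t)\cup S$.

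First substitute the replacements found for the children of $t$. By Observation 8, the resulting graph becomes $\max\{\lambda,c\}$-tame after deleting $A=A_t\cup\sigma(t)\cup S$. Next perform all edits given by Lemma 17. Their compasses avoid the boundary, so by Lemma 16 we obtain a replacement of treewidth at most $\tau(c)+4a$. Finally, compute its type and use that $c$ is good. ∎

### 6.2 Proof of Theorem 6

Decompose $G$ by Proposition 9. For each non-root node $t$, let $\Gamma_t$ be the replacement of $G\langle V_t\rangle$ given by Lemma 20. Let $\hat G_t$ be $G[\beta(t)]$ together with $\Gamma_{t'}$ for all children $t'$ of $t$. By Observation 8, $\hat G_t-A_t$ is $\max\{\lambda,c\}$-tame, so Lemma 19 applies to $\hat G_t$.

Given the terminal set $T$, the *active* nodes are the root, the nodes $\mathrm{top}(v)$ for $v\in T$, and their lowest common ancestors. A child $t'$ of an active node is *open* if its subtree contains an active node. It then contains a unique highest one, which we call $s(t')$.

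Let $T^+$ be the union of $T$ and the sets $\sigma(t)$ over all active or open nodes $t$. Every vertex of $T^+$ lies in the bag of an active node. Classifying the other vertices $v$ by $\mathrm{top}(v)$ partitions $V(G)\setminus T^+$ into the sets
$$J_t=(\beta(t)\setminus T^+)\cup\bigcup_{t'\text{ non-open child of }t}V_{t'}\qquad(t\text{ active}),$$
$$I_{t'}=V_{t'}\setminus\big(V_{s(t')}\cup\sigma(s(t'))\big)\qquad(t'\text{ open}).$$
All neighbors of these sets lie in $T^+$, so their fragments can be replaced simultaneously.

For an open node $t'$, the boundary of $G\langle I_{t'}\rangle$ lies in $\sigma(t')\cup\sigma(s(t'))$. Replace this fragment by Lemma 20. Call the replacement, together with $G[\sigma(t')\cup\sigma(s(t'))]$, a *connector*.

For an active node $t$, run the sparsifier of Lemma 19 on $\hat G_t$. Its terminal set $T_t$ consists of

- the set $\sigma(t)$,
- the vertices $v\in T$ with $\mathrm{top}(v)=t$, and
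- the set $\sigma(t')$ and the interior of $\Gamma_{t'}$, for each open child $t'$.

We run a round when $t$ becomes active and whenever $T_t$ grows. We have $T_t\cap\beta(t)=T^+\cap\beta(t)$. So the non-terminal fragment of $\hat G_t$ is $G\langle J_t\rangle$ with the fragments of the non-open children replaced. The sparsifier therefore supplies a replacement of $G\langle J_t\rangle$. For an open child $t'$, the interior of $\Gamma_{t'}$ has no neighbor in the interior of this replacement, and we discard it.

The output is the union of these graphs and the connectors. It contains $G[T^+]$, because two vertices of $T^+$ in a common bag lie together in an active bag or in a connector. So it is $G$ with all the fragments above replaced.

One new terminal activates at most two nodes and opens at most two children. It changes $O(1)$ connectors and adds $O(1)$ vertices to the sets $T_t$ in total. The distance between two unions is at most the sum of the distances between their corresponding members. The bounds on recourse and time now follow from Lemmas 19 and 20. ∎

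## 7 Conclusions and directions for further research

We showed that every property definable in CMSO/tw+dp can be maintained on every non-trivial minor-closed class, deterministically and in subpolynomial worst-case time.

**Polylogarithmic updates.** Connectivity in forests already requires time $\Omega(\log n)$ per operation [PD06]. Our sparsifiers have polylogarithmic recourse, but the recourse multiplies along the chain of Section 2.4. Can the hierarchy of Lemma 17 be maintained directly, giving polylogarithmic update time?

**Topological minors.** A fragment of CMSO/tw+dp is statically tractable on classes excluding a topological minor [SSSSTV26]. A dynamic version would need new ideas, because these classes contain expanders, which have no useful $r$-divisions.

**Optimization.** The exchange argument of Lemma 15 works for arbitrary additive weights with consistent tie-breaking, but replacement by types does not preserve weights. Can one maintain the minimum weight of a set of bounded annotated treewidth that satisfies a given formula?
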